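\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}
\numberwithin{equation}{section}

\newcommand{\bparagraph}[1]{\vspace{1em}\noindent\textbf{#1}.\hspace{0.2cm}}

\begin{document}

\title[Intersections of closed geodesics in nonpositive curvature]{On the intersections of closed geodesics in nonpositively curved manifolds of arbitrary rank}
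\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete Riemannian manifold of finite volume, bounded nonpositive curvature and dimension $\geq 3$ contains infinitely many pairwise disjoint simple closed geodesics. The metric need not be generic and the rank is arbitrary. Unless the universal cover is Euclidean or the product of a Euclidean space and a surface, these geodesics can be chosen dense in the unit tangent bundle. In a locally symmetric space of noncompact type they can be chosen to equidistribute in the manifold. The main step is a closing lemma which shadows almost every regular geodesic by simple closed ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and Background}
A closed geodesic $c:\RR/\ell\ZZ\to Q$ is \emph{simple} if it is injective. In dimension $\geq3$ there is room for curves to miss each other, and Rademacher~\cite{R} showed that for a generic metric on a closed manifold the prime closed geodesics are simple and pairwise disjoint. Dahinden and de Pooter~\cite{DP} extended this to projected orbits of generic Hamiltonians. Both proofs remove intersections by perturbation, so neither applies to a metric that is given in advance.

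For a given metric much less is known. It is open whether every closed Riemannian manifold has even one simple closed geodesic~\cite{AHS}. Miller and Reid asked whether every hyperbolic $3$-manifold of finite volume has infinitely many, and Burns and Matveev~\cite[Section 5.6]{BM} raise the same question for variable negative curvature in any dimension. Cusped hyperbolic $3$-manifolds were treated by Kuhlmann~\cite{K} and Xia~\cite{X}. The closed case in constant curvature was settled only recently.

\begin{theorem*}[Luo--Markovi\'c~\cite{LM}]
In a closed hyperbolic manifold of dimension $n\geq3$, most long closed geodesics are simple.
\end{theorem*}

Han and Yang~\cite{HY} treat hyperbolic manifolds of finite volume. The proof in~\cite{LM} compares two volumes:
\begin{enumerate}
\item The vectors whose orbit of length $T$ comes within $\rho$ of crossing itself have Liouville measure $O(T^2\rho^{n-2})$.
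\item An orbit that follows a closed geodesic for one period is exponentially close to it in the middle. So a self-intersection of a closed geodesic puts a whole Bowen ball into the set from (1).
\item There are too many closed geodesics for all their Bowen balls to fit there.
\end{enumerate}
Step (2) fails in the presence of flats, where orbits can stay close without converging. A self-intersection is then not inherited by most nearby orbits. Nor is it enough to move the geodesic inside its flat: on a flat Klein bottle, every closed geodesic outside two directions crosses itself. This suggests the following question.

\begin{question}
Do simple closed geodesics remain abundant in nonpositive curvature, and in particular in higher rank?
\end{question}

\subsection{Generalization}
Throughout, $Q$ is a complete connected Riemannian manifold of dimension $n\geq3$ and finite volume, whose sectional curvature is bounded and nonpositive. We scale the metric so that the curvature lies in $[-1,0]$. Closed manifolds of nonpositive curvature are included. We write $Q=\Gamma\backslash X$, where $X$ is the universal cover, and $n_0$ for the dimension of the Euclidean de Rham factor of $X$.

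\begin{theorem}\label{thm:main}
The manifold $Q$ contains infinitely many pairwise disjoint simple closed geodesics. If $n_0\leq n-3$, they can be chosen in distinct free homotopy classes and such that their tangent vectors are dense in the unit tangent bundle $SQ$.
\end{theorem}

The assumption $n\geq 3$ is necessary, since the hyperbolic thrice-punctured sphere has no simple closed geodesic.

Let $\gamma_v$ be the geodesic with initial vector $v$. The \emph{rank} of $v$ is the dimension of the space of parallel Jacobi fields along $\gamma_v$. Its minimum $k\geq1$ is the rank of $Q$, and vectors of rank $k$ are called \emph{regular}. We deduce Theorem~\ref{thm:main} from the following closing lemma.

\begin{theorem}\label{thm:closing}
Suppose that $n_0\leq n-3$, and let $Z\subset Q$ be a finite union of closed geodesics. For Liouville-almost every regular $v\in SQ$ and every $\delta>0$ there are simple closed geodesics $c:\RR/\ell\ZZ\to Q\setminus Z$ of arbitrarily large length $\ell$ such that, for suitable lifts to $X$,
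$$d(c(t),\gamma_v(t))<\delta\qquad\text{for all }t\in[0,\ell].$$
\end{theorem}

\begin{remark}
We do not claim density when $n_0\geq n-2$. The existence problem for arbitrary metrics on simply connected closed manifolds is not settled here.
\end{remark}

\subsection{Notable special cases}
In rank one we have $n_0=0$, so both theorems apply in full. This covers nonpositively curved graph manifolds of rank one. It also answers the question in~\cite{BM} when the volume is finite and the curvature bounded. In higher rank the main examples are products and locally symmetric spaces, such as the quotients of $\mathrm{SL}_r(\RR)/\mathrm{SO}(r)$ by torsion-free lattices.

\begin{corollary}\label{cor:symmetric}
Let $Q$ be a locally symmetric manifold of noncompact type, finite volume and dimension $\geq3$. There is a sequence of pairwise disjoint simple closed geodesics whose normalized length measures converge weakly to the normalized volume of $Q$.
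\end{corollary}

\subsection{Proofs}
We first derive Theorem~\ref{thm:main} and the corollary from Theorem~\ref{thm:closing}. The structure theory that we use is stated in Proposition~\ref{prop:structure}.

\bparagraph{Proof of Theorem~\ref{thm:main}}

\paragraph{(Case $n_0\leq n-3$)} Let $O_1,O_2,\dots$ be a basis of nonempty open subsets of $SQ$. The regular vectors are open and dense, so each $O_i$ contains a set of them of positive measure. Given $c_1,\dots,c_{i-1}$, let $Z$ be their union, and apply Theorem~\ref{thm:closing} to a typical regular $v\in O_i$. For small $\delta$ we obtain a simple closed geodesic $c_i$ that avoids $Z$, satisfies $\dot c_i(0)\in O_i$, and is longer than its predecessors. In nonpositive curvature, freely homotopic closed geodesics have equal length. Hence the classes of the $c_i$ are distinct.

\paragraph{(Case $n_0\geq n-2$)} Here $n_0\geq1$. Write $X=\RR^{n_0}\times Y$. The elements of $\Gamma$ that translate $\RR^{n_0}$ and act trivially on $Y$ form a lattice $\Lambda\subset\RR^{n_0}$. Let $\lambda\in\Lambda$ be a shortest nonzero vector. The lines $p+\RR\lambda$ project to closed geodesics of length $|\lambda|$, and are parametrized by $\lambda^\perp\times Y$. We claim that almost all of these closed geodesics are simple.

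If one is not, then its line contains a point $p$ with
\begin{equation}\label{eq:shift}
ap=p+t\lambda,\qquad a\in\Gamma,\quad 0<t\leq\tfrac12 .
\end{equation}
Fix $a=(a_0,a_Y)$ and suppose that \eqref{eq:shift} occurs on a set of lines of positive measure. Then $a_Y$ fixes a set of positive measure, so it is the identity. Moreover, the affine subspace $S=\{p\in\RR^{n_0}\mid a_0p-p\in\RR\lambda\}$ projects onto $\lambda^\perp$, so it contains a hyperplane $H$ transverse to $\lambda$. On $S$ the number $t$ is an affine function of $p$. It has no zero because $\Gamma$ acts freely, so it is constant.

The linear part $A$ of $a_0$ is therefore the identity or the reflection in the direction space of $H$. In the first case $t\lambda\in\Lambda$. In the second case $a^2$ is the translation by $t(\lambda+A\lambda)$, which is nonzero since $\Gamma$ is torsion-free. Either way we have found a nonzero element of $\Lambda$ shorter than $\lambda$. This contradiction proves the claim.

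The space of lines has dimension $n-1\geq2$, so the lines whose projections meet a given closed geodesic form a null set. We can thus choose disjoint simple closed geodesics one after another. \qed

\bparagraph{Proof of Corollary~\ref{cor:symmetric}}
Here $n_0=0$, and almost every vector is regular. A regular vector has a nonzero component in each irreducible factor. By Moore's ergodicity theorem~\cite{Mo}, almost every geodesic is therefore equidistributed in $Q$. Choose $c_i$ inductively as above, shadowing such a geodesic so closely and for so long that the first $i$ members of a dense sequence in $C_c(Q)$ have the correct averages along $c_i$ up to $1/i$. \qed

\subsection{Sketch of proof of Theorem~\ref{thm:closing}}
From~\cite{LM} we take the volume comparison, and the device of cutting a closed geodesic far from its self-intersection. Constant curvature, compactness and the Anosov property all have to be replaced. In this sketch we ignore factors that grow at an arbitrarily small exponential rate in $T$.

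Recurrence produces closed geodesics of length about $T$. We weight each by the inverse Jacobian of the exponential map along one period. Their total weight is bounded below. Each lies in a $k$-flat and has a $(k-1)$-dimensional family of closed parallels. Suppose that none of the nearby parallels is simple.

A segment that follows such a geodesic comes exponentially close to the flat, say within $\rho$. It may still be tilted inside the flat. We keep only those segments whose tilt is so small that they stay within $O(\rho)$ of a single parallel. A fixed point argument (Lemma~\ref{lem:middle}) shows that this costs a factor $\rho^{k-1}$ in measure. We do not pay for the position in the flat, because every nearby parallel crosses itself.

The segments that we keep nearly cross themselves, and all such segments together have measure at most $\rho^{n-2}$. So the total weight is at most
$$\rho^{n-2}/\rho^{k-1}=\rho^{n-k-1}.$$
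This is a contradiction if $n-k\geq2$, which is equivalent to $n_0\leq n-3$.

\bparagraph{Outline of the paper} Section~\ref{sec:prelim} contains the geometric lemmas about flats and the estimates for Jacobians. Section~\ref{sec:proof} carries out the volume comparison.

\section{Preliminaries}\label{sec:prelim}

We denote the geodesic flow by $\varphi^t$, and the segment from $x$ to $y$ in $X$ by $[x,y]$. We often use the following facts, see~\cite{B95}. The distance between two constant speed geodesics in $X$ is a convex function of time. So is the distance from a geodesic to a flat. The nearest point projection to a flat is $1$-Lipschitz.

\subsection{Regular flats}

\begin{proposition}\label{prop:structure}
Under our standing assumptions the following hold.
\begin{enumerate}
\item (Ballmann~\cite{B85}, Burns--Spatzier~\cite{BS}) In the de Rham decomposition $X=\RR^{n_0}\times X_1\times\dots\times X_s$, each $X_j$ either has rank one or is a symmetric space of noncompact type and higher rank.
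\item (Ballmann--Brin--Eberlein~\cite{BBE}) The regular vectors are open and dense.
\item (Eberlein~\cite{E}) The elements of $\Gamma$ that translate $\RR^{n_0}$ and act trivially on the other factors form a lattice in $\RR^{n_0}$.
\end{enumerate}
\end{proposition}

The linear part of the action of $\Gamma$ on $\RR^{n_0}$ preserves the lattice in (3), so it is finite. We can therefore fix a subgroup $\Gamma_0\subseteq\Gamma$ of finite index that preserves every factor, acts by translations on $\RR^{n_0}$, and acts on each higher rank factor through the identity component of its isometry group. We put $Q_0=\Gamma_0\backslash X$.

A vector $v$ is regular exactly if each of its components $v_1,\dots,v_s$ is nonzero and regular in its factor. Then $\gamma_v$ lies in a unique $k$-flat $F(v)$, which is the product of $\RR^{n_0}$ with one maximal flat from each $X_j$. This flat depends continuously on $v$, and the parallel Jacobi fields along $\gamma_v$ are tangent to it.

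We have $n-k=\sum_j(\dim X_j-\rank X_j)$. Every summand is at least $1$, with equality only for a surface. Hence
\begin{equation}\label{eq:codim}
n_0\leq n-3\quad\Longleftrightarrow\quad n-k\geq2 .
\end{equation}

\subsubsection{Closing}
The next lemma is a variant of the closing lemma in~\cite{BBS}.

\begin{lemma}\label{lem:close}
Let $v\in SX$ be regular with foot point $o$, and let $\varepsilon>0$. There is a neighbourhood $W$ of $v$ such that the following holds for all large $T$. If $w\in W$, $g\in\Gamma_0$ and $\varphi^Tw\in gW$, then $g$ acts as a translation on a $k$-flat that meets $B(o,\varepsilon)$.
\end{lemma}

\begin{proof}
Consider sequences $w_i\to v$, $T_i\to\infty$ and $g_i\in\Gamma_0$ with $g_i^{-1}\varphi^{T_i}w_i\to v$. It suffices to show that for large $i$ the element $g_i$ translates a $k$-flat whose distance from $o$ tends to zero. We argue in each factor separately, keeping the same letters for the components. There is nothing to prove for $\RR^{n_0}$. In any other factor,
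$$g_io\to\gamma_v(+\infty),\qquad g_i^{-1}o\to\gamma_v(-\infty).$$

In a rank one factor $\gamma_v$ bounds no flat strip. By~\cite[Lemma III.3.2]{B95}, $g_i$ then has an axis whose end points converge to those of $\gamma_v$. By~\cite[Lemma III.3.1]{B95}, the distance from $o$ to this axis tends to zero.

In a symmetric factor, let $b^\pm$ be the opposite Weyl chambers at infinity that contain $\gamma_v(\pm\infty)$. The Cartan projection of $g_i$ tends to infinity in a regular limiting direction. By the Cartan decomposition, $g_i$ therefore converges to the constant map $b^+$, uniformly on compact sets of chambers opposite to $b^-$. So $g_i$ eventually maps any small closed ball around $b^+$ in the Furstenberg boundary into itself, and it fixes a chamber $b_i^+\to b^+$. The same argument for $g_i^{-1}$ gives a fixed chamber $b_i^-\to b^-$. For large $i$ these chambers are opposite, and the flats joining them converge to $F(v)$. An element of the identity component that fixes two opposite chambers translates the flat joining them.
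\end{proof}

\subsubsection{Attraction to a flat}

\begin{lemma}\label{lem:attract}
Let $K\subset SX$ be a compact set of regular vectors. There are $L\geq1$ and $\theta,\varepsilon_1\in(0,1)$ with the following property. Let $c$ be a regular unit speed geodesic with flat $F$, and let $\sigma:[t_-,t_+]\to X$ be a constant speed geodesic with $d(\sigma,c)\leq\varepsilon_1$ on its domain. Suppose that $[t_-,t]$ and $[t,t_+]$ each contain $N$ disjoint intervals of length $2L$ at whose midpoints $\dot c\in\Gamma K$. Then
$$\dist(\sigma(t),F)\leq\theta^N.$$
\end{lemma}

\begin{proof}
By compactness there is $L\geq 1$ such that, for $v\in K$, no nonzero Jacobi field along $\gamma_v|_{[-L,L]}$ is both parallel and orthogonal to $F(v)$. We claim that there are $\theta,\varepsilon_1\in(0,1)$ such that $f=\dist(\sigma,F(v))$ satisfies
\begin{equation}\label{eq:onestep}
f(0)\leq\theta\max\{f(-L),f(L)\}
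\end{equation}
whenever $v\in K$ and $d(\sigma,\gamma_v)\leq\varepsilon_1$ on $[-L,L]$.

Otherwise there are $v_i\to v$ in $K$ and $\sigma_i\to\gamma_v$ such that $\mu_i=\max f_i(\pm L)$ is positive and $f_i(0)/\mu_i\to1$. Let $\tau_i:[-L,L]\to F(v_i)$ be the geodesic joining the projections of $\sigma_i(\pm L)$. Geodesics depend smoothly on their end points, so a subsequence of $\mu_i^{-1}\exp_{\tau_i}^{-1}\sigma_i$ converges to a Jacobi field $Y$ along $\gamma_v$. It satisfies
$$\max|Y(\pm L)|=1\leq|Y(0)|.$$
The component of $Y$ tangent to $F(v)$ is affine and vanishes at $\pm L$, so it is zero. The convex function $|Y|^2$ must be constant, and $(|Y|^2)''\geq2|Y'|^2$ shows that $Y$ is parallel. This contradicts the choice of $L$ and proves \eqref{eq:onestep}.

In the situation of the lemma, the convex function $f\leq1$ is nonincreasing on $[t_-,t]$ or nondecreasing on $[t,t_+]$. Apply \eqref{eq:onestep} successively to the $N$ intervals on that side.
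\end{proof}

\subsubsection{Prescribing the middle of a segment}
Let $F$ be a $k$-flat, identified with $\RR^k$, and let $\pi_F$ be the nearest point projection. If $\sigma:[0,1]\to X$ is the geodesic from $x$ to $y$, we put
$$\Psi(x,y)=\big(\pi_F\,\sigma(\tfrac15),\ \pi_F\,\sigma(\tfrac45)\big)\in F\times F.$$
The point of the following estimate is that it does not depend on the length of the segments. We write $|A|$ for Lebesgue measure.

\begin{lemma}\label{lem:middle}
Let $x_0,y_0\in F$, $(p_0,q_0)=\Psi(x_0,y_0)$ and $0<\varepsilon\leq1$. Let $A\subset F\times F$ be a Borel set of pairs $(p,q)$ with $|p-p_0|,|q-q_0|\leq\varepsilon/100$. Then
$$\operatorname{vol}\big\{(x,y)\in B(x_0,\varepsilon)\times B(y_0,\varepsilon)\mid\Psi(x,y)\in A\big\}\geq c_n\,\varepsilon^{2(n-k)}|A|,$$
where $c_n>0$ depends only on $n$.
\end{lemma}

\begin{proof}
Trivialize the normal bundle of $F$ over the closed balls of radius $\varepsilon/2$ around $x_0$ and $y_0$ by radial parallel transport. For $x',y'$ in these balls and $\xi,\zeta\in\RR^{n-k}$ of norm at most $\varepsilon/100$, put $x=\exp_{x'}\xi$ and $y=\exp_{y'}\zeta$. In nonpositive curvature these coordinates are injective and have Jacobian at least $1$. Since the curvature is bounded, the maps $x'\mapsto x$ and $y'\mapsto y$ have Lipschitz constants depending only on $n$.

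Fix $\xi,\zeta$ and put $\psi(x',y')=\Psi(x,y)$. By convexity $\psi$ is Lipschitz, again with a constant depending only on $n$. Also by convexity, each component of $\psi$ is within $\varepsilon/100$ of the corresponding component of
$$M(x',y')=\big(\tfrac45x'+\tfrac15y',\ \tfrac15x'+\tfrac45y'\big).$$
Use the maximum of the two Euclidean norms on $F\times F$. Then $M^{-1}$ has norm $5/3$, so $M^{-1}\psi$ is within $\varepsilon/60$ of the identity. For $a\in A$, the point $M^{-1}a$ is within $\varepsilon/60$ of $(x_0,y_0)$. Thus
$$u\longmapsto u-M^{-1}\psi(u)+M^{-1}a$$
maps the closed ball of radius $\varepsilon/2$ around $(x_0,y_0)$ into itself. Brouwer's theorem gives a fixed point, which solves $\psi(u)=a$.

The Lipschitz map $\psi$ therefore maps $\psi^{-1}(A)$ onto $A$. Hence $|\psi^{-1}(A)|$ is at least a dimensional constant times $|A|$. Integration over $\xi$ and $\zeta$ finishes the proof.
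\end{proof}

\subsection{The measure on segments}
Let $m$ be the Liouville measure, which is finite on $SQ_0$. The map $(v,t)\mapsto(\gamma_v(0),\gamma_v(t))$, for $t>0$, carries $dm\,dt$ to the measure
$$d\nu=\frac{dx\,dy}{J(x,y)},\qquad J(x,y)=d(x,y)^{n-1}G(x,y)$$
on $X\times X$. Here $G(x,y)$ is the Jacobian of $\exp_x$ at $\exp_x^{-1}y$, and $1\leq G\leq e^{(n-1)d(x,y)}$. Polar coordinates give
\begin{equation}\label{eq:polar}
\int_{B(x,R)}\frac{dy}{J(x,y)}=R\cdot\operatorname{vol}(S^{n-1}).
\end{equation}
For a $\Gamma_0$-invariant set of pairs, $\nu_0$ denotes the measure of its quotient by $\Gamma_0$.

\subsubsection{Tame segments}
To control the ends of $Q$, we fix $\eta\in(0,\frac14)$ and the preimage $\Ccal\subset X$ of a nonempty compact subset of $Q$. Let $T\geq1$.

\begin{definition}
A geodesic segment is \emph{tame} if its length is at most $T+1$, its part outside $\Ccal$ has length at most $2\eta T$, and it lies within distance $2\eta T$ of $\Ccal$.
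\end{definition}

Subsegments of tame segments are tame. We write
$$A\lesssim B\quad\text{if}\quad A\leq Ce^{C_n\eta T}B.$$
Here $C_n$ depends \emph{only on $n$}. The constant $C$ may depend on the fixed data, such as $Q$, $Z$, $\eta$ and $\Ccal$, but not on $T$, on the parameter $\rho$ below, or on the points and group elements involved. In particular $T\lesssim1$.

\begin{lemma}\label{lem:cusp}
If $\dist(x,\Ccal)\leq2\eta T+1$, then
$$\#\{a\in\Gamma\mid d(x,ax)\leq1\}\lesssim1,\qquad d(x,ax)\gtrsim1\quad\text{for all }a\in\Gamma\setminus\{1\}.$$
\end{lemma}

\begin{proof}
Let $x_0\in\Ccal$ be nearest to $x$. Let $r_0\in(0,1]$ be a lower bound for the injectivity radius of $Q$ on $\Gamma\backslash\Ccal$. The balls $B(ax_0,r_0)$ with $d(x,ax)\leq1$ are disjoint, have at least Euclidean volume, and lie in $B(x,2\eta T+3)$. The latter ball has volume $\lesssim1$, which gives the first bound. If $a\neq1$, the powers $a^j$ with $0\leq j\leq1/d(x,ax)$ are distinct and move $x$ by at most $1$. This gives the second bound.
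\end{proof}

\begin{lemma}\label{lem:jacobian}
There is $\varepsilon_2\in(0,\frac14)$, independent of $T$, such that the following hold.
\begin{enumerate}
\item If $[x,y]$ is tame and $d(x,x'),d(y,y')\leq\varepsilon_2$, then
$$G(x,y)\lesssim G(x',y')\lesssim G(x,y).$$
\item If an element of $\Gamma$ translates a unit speed geodesic $c$ by $\ell\in(0,T+1]$, then
$$G(c(r),c(r+\ell))\lesssim G(c(0),c(\ell))\qquad\text{for all }r\in\RR.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For a unit vector $v$, consider the sphere of radius $1/\eta$ around $\gamma_v(-1/\eta)$. Let $u(v)$ be the trace of its shape operator at $\gamma_v(0)$. The function $u$ is continuous and $\Gamma$-invariant, and $0\leq u\leq2(n-1)$.

Along a unit speed geodesic $\gamma$, let $U\geq0$ be the shape operator of the spheres around $\gamma(0)$. Then
$$\frac d{dt}\log G(\gamma(0),\gamma(t))=\tr U(t)-\frac{n-1}t.$$
Fix $t\geq1/\eta$, and let $U_1$ be the shape operator of the spheres around $\gamma(t-1/\eta)$. Both operators solve the same Riccati equation. Their difference $D=U_1-U$ is nonnegative and satisfies $D'=-D^2-UD-DU$. Hence $(\tr D)'\leq-(\tr D)^2/(n-1)$, and integration over $(t-1/\eta,t]$ gives
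$$0\leq u(\dot\gamma(t))-\tr U(t)\leq(n-1)\eta.$$
For any segment $[x,y]$ of length $l$ it follows that
\begin{equation}\label{eq:additive}
\Big|\log G(x,y)-\int_{[x,y]}u\,\Big|\leq(n-1)\big(\eta l+\log(1+l)\big)+C.
\end{equation}
This proves (2), because the integral of $u$ over one period does not depend on the starting point.

Statement (1) is clear if $d(x,y)\leq2$. Otherwise parametrize both segments affinely on the same interval. They are pointwise $\varepsilon_2$-close by convexity. Wherever the first lies in $\Ccal$, their unit tangent vectors are uniformly close. For small $\varepsilon_2$, the values of $u$ there differ by at most $\eta$. The remaining parts change the integral by at most $C_n\eta T$, and the difference in length changes it by a bounded amount. Now apply \eqref{eq:additive}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We prove Theorem~\ref{thm:closing}. Let $\tilde Z\subset X$ be the preimage of $Z$.

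\subsection{Segments that nearly intersect}
For $0<\rho\leq1$, let $\Ncal(\rho)$ be the set of pairs $(x,y)$ such that $[x,y]$ is tame and contains
\begin{itemize}
\item two points $p,q$ with $d(ap,q)\leq\rho$ for some $a\in\Gamma\setminus\{1\}$, or
\item a point within distance $\rho$ of $\tilde Z$.
\end{itemize}
The following is our version of the measure estimate in~\cite{LM}. The identity \eqref{eq:polar} takes the place of their orbit count.

\begin{proposition}\label{prop:near}
We have $\nu_0(\Ncal(\rho))\lesssim\rho^{n-2}$.
\end{proposition}

\begin{proof}
Let $\iota\in(0,1]$, with $\iota\gtrsim1$, be the lower bound for displacements from Lemma~\ref{lem:cusp}. All tame segments together have measure $\lesssim1$. So we may assume that $100\rho\leq\min\{\iota,\varepsilon_2\}$. Let $E_1,E_2\subset SQ_0$ be the sets of initial vectors of the two kinds of segments. Since $\nu_0(\Ncal(\rho))\leq(T+1)\,m(E_1\cup E_2)$, it suffices to bound $m(E_1)$ and $m(E_2)$.

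The $2\rho$-neighbourhood of the preimage of $Z$ in $Q_0$ has volume at most $C\rho^{n-1}$. An orbit starting in $E_2$ spends time at least $2\rho$ there during $[-1,T+2]$. Invariance of $m$ gives $2\rho\,m(E_2)\leq C(T+3)\rho^{n-1}$, as required.

Let $\Lcal$ be the set of pairs $(x,y)$ that are $\rho$-close to the respective end points of a tame segment and satisfy $d(ax,y)\leq3\rho$ for some $a\neq1$. Take $w\in E_1$, with $p=\gamma_w(s_0)$ and $q=\gamma_w(t_0)$. After exchanging $p$ and $q$ and inverting $a$ if necessary, we have $t_0-s_0\geq\iota-\rho>2\rho$. Then $(\gamma_w(s),\gamma_w(t))\in\Lcal$ whenever $|s-s_0|,|t-t_0|\leq\rho$. By Fubini's theorem and invariance of $m$,
\begin{equation}\label{eq:loops}
4\rho^2\,m(E_1)\leq(T+3)\,\nu_0(\Lcal).
\end{equation}

Fix $x$, and consider an element $a$ that occurs for some pair $(x,y)\in\Lcal$. There is a tame segment $[p,q]$ with $d(x,p)\leq\rho$ and $d(ax,q)\leq4\rho$. By Lemma~\ref{lem:jacobian}, the function $G(x,\cdot)$ is comparable to $G(p,q)$ on $B(ax,\varepsilon_2/2)$. The distance from $x$ is at most $T+3$ on this ball, and at least $\iota/2$ on $B(ax,3\rho)$. Therefore
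$$\int_{B(ax,3\rho)}\frac{dy}{J(x,y)}\lesssim\rho^n\int_{B(ax,\varepsilon_2/2)}\frac{dy}{J(x,y)}.$$
By Lemma~\ref{lem:cusp} the larger balls overlap with multiplicity $\lesssim1$. We sum over $a$, apply \eqref{eq:polar} with $R=T+3$, and integrate over $x\in Q_0$. This yields $\nu_0(\Lcal)\lesssim\rho^n$, and \eqref{eq:loops} gives $m(E_1)\lesssim\rho^{n-2}$.
\end{proof}

\subsection{Choice of constants}
Fix $\delta>0$ and a set $P\subset SX$ of regular vectors of positive measure. We will find arbitrarily long simple closed geodesics in $Q\setminus Z$, each of which $\delta$-shadows the orbit of \emph{some} vector in $P$. This implies Theorem~\ref{thm:closing}. Indeed, the regular vectors for which the conclusion fails with a given $\delta$ and a given lower bound on $\ell$ then form a null set, and countably many such choices suffice.

We shrink $P$ several times, always keeping its measure positive. Birkhoff's theorem is applied to the flow on $SQ_0$.

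\paragraph{(Step 1)} We may assume that $P\subset V$, where $V$ is open and $\overline V$ lies in the interior of a compact set $K$ of regular vectors. Lemma~\ref{lem:attract} provides $L$, $\theta$ and $\varepsilon_1$.

For almost every $w\in V$, the time that its orbit spends in $\Gamma_0V$ during $[0,T]$ is $\beta(w)T+o(T)$, with $\beta(w)>0$. By Egorov's theorem we may assume that on $P$ the error is uniform and $\beta$ is bounded away from zero. Hence there is $\kappa>0$ such that for large $T$ and all $w\in P$:
\begin{equation}\label{eq:frequent}
\parbox{0.8\textwidth}{each subinterval of $[0,T]$ of length $T/20$ contains at least $\kappa T$ disjoint intervals of length $2L$ at whose midpoints $\dot\gamma_w\in\Gamma_0V$.}
\end{equation}
We put
$$\rho=\theta^{\kappa T}.$$

\paragraph{(Step 2)} Choose $\eta\in(0,\frac14)$ so small that
\begin{equation}\label{eq:eta}
C_n\eta<\kappa\,|\log\theta|,
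\end{equation}
where $C_n$ is the dimensional constant in the final estimate \eqref{eq:final}. Choose a compact subset of $Q$ whose complement has very small volume. By the theorems of Birkhoff and Egorov we may shrink $P$ so that, for large $T$ and all $w\in P$, the projection of $\gamma_w|_{[0,T]}$ spends time at most $\eta T$ outside this subset. Let $\Ccal$ be the preimage of its closed $1$-neighbourhood. Lemma~\ref{lem:jacobian} provides $\varepsilon_2$.

\paragraph{(Step 3)} Pick $v$ in the support of $m|_P$, with foot point $o$. Choose $\varepsilon>0$ with
$$100\varepsilon\leq\min\{\delta,\varepsilon_1,\varepsilon_2\},\qquad 100\varepsilon\leq d(o,ao)\quad\text{for all }a\in\Gamma\setminus\{1\}.$$
We also take $\varepsilon$ so small that the following holds. If two unit speed geodesics are $6\varepsilon$-close on an interval of length $\geq1$, and the tangent vector of the first lies in $\Gamma_0V$ at some time in this interval, then that of the second lies in $\Gamma_0K$ at the same time.

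Let $W$ be the neighbourhood of $v$ from Lemma~\ref{lem:close}, made so small that its foot points lie in $B(o,\varepsilon)$. Replace $P$ by $P\cap W$. This set embeds in $SQ_0$.

From now on all these choices are fixed, and only $T$ varies.

\subsection{The weight of the closed geodesics}
Let $P_T=\{w\in P\mid\varphi^Tw\in\Gamma_0P\}$. By the mean ergodic theorem there are arbitrarily large $T$ with
\begin{equation}\label{eq:return}
m(P_T)\geq\frac{m(P)^2}{2\,m(SQ_0)}.
\end{equation}
We consider only such $T$. Let $\Gcal$ be the finite set of $g\in\Gamma_0$ for which there is $w_g\in P$ with $\varphi^Tw_g\in gP$.

By Lemma~\ref{lem:close}, each $g\in\Gcal$ translates a $k$-flat $F_g$ that meets $B(o,\varepsilon)$. Choose a unit speed line $c_g$ in $F_g$ with
$$c_g(0)\in B(o,\varepsilon),\qquad g\,c_g(t)=c_g(t+\ell_g),\qquad \ell_g>0.$$
The end points of $c_g|_{[0,\ell_g]}$ are $2\varepsilon$-close to those of $\gamma_{w_g}|_{[0,T]}$. So $|\ell_g-T|\leq4\varepsilon$, and by convexity
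\begin{equation}\label{eq:shadow}
d(c_g(t),\gamma_{w_g}(t))\leq6\varepsilon\qquad\text{for }0\leq t\leq\max\{T,\ell_g\}.
\end{equation}
By Step 3 the line $c_g$ is regular, and hence $F_g$ is its flat. Since $c_g$ is periodic modulo $\Gamma_0$, \eqref{eq:shadow} has two further consequences for large $T$.
\begin{itemize}
\item[(a)] For every $r\in\RR$, a segment whose end points are within $3\varepsilon$ of $c_g(r)$ and $c_g(r+\ell_g)$ is tame. This follows from Step 2 and convexity.
\item[(b)] Every interval of length $\ell_g/5$ contains at least $\kappa T$ disjoint intervals of length $2L$ at whose midpoints $\dot c_g\in\Gamma_0K$. Indeed, modulo $\ell_g$ it contains a subinterval of $[0,T]$ of length $T/20$, so \eqref{eq:frequent} and Step 3 apply.
\end{itemize}

We define the \emph{weight} of $g$ as
$$\omega(g)=\frac1{G(c_g(0),c_g(\ell_g))}.$$

\begin{lemma}\label{lem:total}
We have $\sum_{g\in\Gcal}\omega(g)\gtrsim1$.
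\end{lemma}

\begin{proof}
The pairs $(\gamma_w(0),\gamma_w(t))$ with $w\in P_T$ and $|t-T|\leq\varepsilon$ have $\nu$-measure $2\varepsilon\,m(P_T)$, which is bounded below by \eqref{eq:return}. They are covered by the sets $B(c_g(0),3\varepsilon)\times B(c_g(\ell_g),3\varepsilon)$ with $g\in\Gcal$. By (a) and Lemma~\ref{lem:jacobian}, each of these sets has measure $\lesssim\omega(g)$.
\end{proof}

\subsection{Obstructed families}
Let $D_g$ be the ball of vectors $z$ tangent to $F_g$ and orthogonal to $c_g$, with $|z|\leq\varepsilon/400$. It has dimension $k-1$. For $k=1$ it is a point, to which we give measure $1$. Each line $c_g+z$ is translated by $g$, so it projects to a closed geodesic $\RR/\ell_g\ZZ\to Q$.

\begin{definition}
The element $g\in\Gcal$ is \emph{obstructed} if, for every $z\in D_g$, this closed geodesic is not simple or meets $Z$.
\end{definition}

We allow twenty places at which to cut $c_g$. For $j\in\{0,\dots,19\}$ and $r=j\ell_g/20$, put
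$$U_{g,j}=B(c_g(r),\varepsilon)\times B(c_g(r+\ell_g),\varepsilon).$$

\begin{proposition}\label{prop:obstructed}
Let $T$ be large. If $g$ is obstructed, then for some $j$
$$\nu\big(U_{g,j}\cap\Ncal(4\rho)\big)\gtrsim\rho^{k-1}\omega(g).$$
\end{proposition}

\begin{proof}
We drop the index $g$ and write $c_z=c+z$. We may assume that $\rho\leq\varepsilon/400$.

\paragraph{(Choice of the cut)} For each $z\in D$ there are times $s\leq t\leq s+\ell/2$ such that
\begin{equation}\label{eq:cross}
a\,c_z(s)=c_z(t)\ \text{ for some }a\in\Gamma\setminus\{1\},\qquad\text{or}\qquad c_z(s)\in\tilde Z.
\end{equation}
We may shift both times by a multiple of $\ell$, conjugating $a$ by a power of $g$. So for one of the twenty values $r=j\ell/20$ we can arrange that
\begin{equation}\label{eq:window}
r+0.22\,\ell\leq s\leq t\leq r+0.77\,\ell.
\end{equation}
For each $j$, the set of $z\in D$ for which \eqref{eq:cross} and \eqref{eq:window} can be satisfied is closed, because $\Gamma$ acts properly. We fix $j$ such that this set $D'$ has measure at least $|D|/20$.

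\paragraph{(Choice of the segments)} Let $A\subset F\times F$ consist of the pairs
$$p=c_z(r+\tfrac15\ell+\alpha),\qquad q=c_z(r+\tfrac45\ell+\beta)+z',$$
where $z\in D'$, $|\alpha|,|\beta|\leq\varepsilon/400$, and $z'$ is tangent to $F$ and orthogonal to $c$ with $|z'|\leq\rho$. Then $|A|\gtrsim\rho^{k-1}$. We apply Lemma~\ref{lem:middle} with $x_0=c(r)$ and $y_0=c(r+\ell)$. It shows that
$$S=\{(x,y)\in U_{g,j}\mid\Psi(x,y)\in A\}$$
has volume $\gtrsim\rho^{k-1}$. By (a) and both parts of Lemma~\ref{lem:jacobian}, we have $1/J\gtrsim\omega(g)$ on $U_{g,j}$. Hence $\nu(S)\gtrsim\rho^{k-1}\omega(g)$.

\paragraph{(The segments nearly intersect)} It remains to show that $S\subset\Ncal(4\rho)$. Let $(x,y)\in S$, with $\Psi(x,y)=(p,q)$ as above. Parametrize $[x,y]$ affinely by $\sigma:[r,r+\ell]\to X$. This segment is tame by (a), and it is $\varepsilon$-close to $c$. By (b) and Lemma~\ref{lem:attract}, the points $\sigma(r+\frac15\ell)$ and $\sigma(r+\frac45\ell)$ are within $\rho$ of $F$, and thus within $\rho$ of their projections $p$ and $q$. They are therefore within $2\rho$ of
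$$c_z(r+\tfrac15\ell+\alpha)\qquad\text{and}\qquad c_z(r+\tfrac45\ell+\beta),$$
respectively. By convexity, every point of $c_z$ between these two is within $2\rho$ of $[x,y]$. For large $T$ this includes $c_z(s)$ and $c_z(t)$, by \eqref{eq:window}. Now \eqref{eq:cross} shows that $(x,y)\in\Ncal(4\rho)$.
\end{proof}

Moving the cut must not make the sets $U_{g,j}$ overlap too much in the quotient.

\begin{lemma}\label{lem:overlap}
Fix $j$. For every $(x,y)\in X\times X$, the number of pairs $(h,g)\in\Gamma_0\times\Gcal$ with $(x,y)\in hU_{g,j}$ is $\lesssim1$.
\end{lemma}

\begin{proof}
For such a pair, $\hat g=hgh^{-1}$ satisfies $d(\hat gx,y)\leq2\varepsilon$. By (a) and Lemma~\ref{lem:cusp} there are $\lesssim1$ possibilities for $\hat g$.

Suppose that $(h,g)$ and $(h',g')$ give the same $\hat g$. Then $\ell_g=\ell_{g'}$, since both equal the translation length of $\hat g$. So the two pairs use the same time $r$. The function $t\mapsto d(hc_g(t),h'c_{g'}(t))$ is convex and periodic, hence constant, and at $t=r$ it is at most $2\varepsilon$. Evaluating at $t=0$ gives $d(ho,h'o)\leq4\varepsilon$. By Step 3 we get $h=h'$, and then $g=g'$.
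\end{proof}

\subsection{Conclusion}
Suppose that every $g\in\Gcal$ is obstructed. We apply, in this order, Lemma~\ref{lem:total}, Proposition~\ref{prop:obstructed}, Lemma~\ref{lem:overlap} and Proposition~\ref{prop:near}:
\begin{equation}\label{eq:final}
\begin{split}
1&\lesssim\sum_{g\in\Gcal}\omega(g)\lesssim\rho^{1-k}\sum_{j=0}^{19}\sum_{g\in\Gcal}\nu\big(U_{g,j}\cap\Ncal(4\rho)\big)\\
&\lesssim\rho^{1-k}\,\nu_0(\Ncal(4\rho))\lesssim\rho^{n-k-1}.
\end{split}
\end{equation}
By \eqref{eq:codim} the last exponent is at least $1$. Thus $1\leq Ce^{C_n\eta T}\theta^{\kappa T}$, which contradicts \eqref{eq:eta} when $T$ is large.

So for every large $T$ satisfying \eqref{eq:return}, some $g\in\Gcal$ is not obstructed. For a suitable $z\in D_g$, the line $c_g+z$ projects to a simple closed geodesic in $Q\setminus Z$ of length $\ell_g\geq T-4\varepsilon$. By \eqref{eq:shadow} it stays within $7\varepsilon<\delta$ of $\gamma_{w_g}$ on $[0,\ell_g]$, and $w_g\in P$. This proves Theorem~\ref{thm:closing}. \qed

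\end{document}
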